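\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rad}{rad}

\title{A solution of Rubel's problem:\\ one asymptotic path for all derivatives of an entire function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that for every transcendental entire function $f$ there is a path on which $f$ and all its derivatives tend to infinity. This answers a question of Rubel from 1984. Each derivative grows faster than every power of the arc length of the path, and $|f^{(k)}|\ge |f|^{1-o(1)}$ on the path for every $k$. No assumption is made on the growth or the singular values of $f$.
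\end{abstract}

\section{Introduction}

By Iversen's theorem, every non-constant entire function tends to infinity along some path. Rubel asked whether, for a transcendental entire function $f$, there is always a path on which both $f$ and $f'$ tend to infinity; see \cite{LR,L1,L2}. The best known results concern the following properties of a path $\gamma$ tending to infinity:
\begin{equation}\label{classical}
\lim_{z\to\infty,\ z\in\gamma}\frac{\log|f^{(k)}(z)|}{\log|z|}=+\infty,
\qquad
\int_\gamma |f^{(k)}(z)|^{-p}\,|dz|<\infty\quad\text{for all }p>0 .
\end{equation}
\begin{itemize}
\item Lewis, Rossi and Weitsman \cite{LRW}, extending work of Huber and Talpur, proved that every transcendental entire function has a path satisfying \eqref{classical} for $k=0$.
\item Langley \cite{L1} obtained one path satisfying \eqref{classical} for all $k\ge0$ when $f$ has finite order. He allows finitely many poles.
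\item Langley \cite{L2} obtained the same conclusion when $f^{-1}$ has a logarithmic singularity over $\infty$, in particular for the Eremenko--Lyubich class.
\end{itemize}
To our knowledge, the question has remained open for general entire functions, even for the pair $f,f'$.

More is known if one asks for points instead of a path. Wiman--Valiron theory gives a sequence on which all derivatives tend to infinity. Gordon \cite{G} proved the same for unbounded functions in the disc; see \cite{M} for other domains. Bergweiler and Eremenko \cite{BE}, proving a conjecture of Weitsman, showed that every large $w$ has a preimage $z$ with $|f'(z)|\ge|w|^{1-\eps}$.

We answer Rubel's question for all derivatives at once. We also show that the Bergweiler--Eremenko inequality holds for every derivative along the path.

\begin{theorem}\label{main}
Let $f$ be a transcendental entire function, let $a>0$, and let $G$ be a component of $\{|f|>a\}$. There is a polygonal path $\gamma:[0,\infty)\to G$, parametrized by arc length and tending to infinity, such that for every integer $k\ge0$
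\[
\lim_{t\to\infty}\frac{\log|f^{(k)}(\gamma(t))|}{\log t}=+\infty
\qquad\text{and}\qquad
\liminf_{t\to\infty}\frac{\log|f^{(k)}(\gamma(t))|}{\log|f(\gamma(t))|}\ge1 .
\]
\end{theorem}

\begin{corollary}
Every transcendental meromorphic function in $\C$ with finitely many poles has a path satisfying \eqref{classical} for all $k\ge0$.
\end{corollary}

To deduce the corollary, subtract the principal parts, apply Theorem~\ref{main}, discard an initial arc, and use $|\gamma(t)|\le t+O(1)$. The constant $1$ in the theorem is sharp, as $e^z$ shows. One cannot even require $|f'|\ge c|f|$: for $f(z)=\cos\sqrt z$ we have $f'/f\to0$ on every path on which $f\to\infty$.

\paragraph{Method.}
For a function of infinite order, sets where one derivative is small can obstruct a path at arbitrarily small scales. We therefore prove a scale-invariant local statement, the Proposition in \S\ref{sec:prop}. It multiplies $|f|$ by a large constant while keeping $f,\dots,f^{(n)}$ large.

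Its proof is by induction on $n$. We run a random walk in a component of $\{|f|<1\}$, so that $\log|f|$ does not decrease on average. As long as $f^{(n)}$ is not far below its Cauchy bound, all of $f',\dots,f^{(n)}$ are large at most points near the walk. When $f^{(n)}$ becomes too small, we use the induction hypothesis for $f'$ to reach a point where it is large again (Lemma~\ref{repair}). This repair may decrease $|f|$ by about the local oscillation of $f$, and there is no uniform bound on the number of repairs. The main point is that the losses can be made summable. This rests on Lemma~\ref{flat}: the walk rarely visits a disc on which $f$ oscillates noticeably and yet is extremely close to a polynomial of degree less than $n$.

Brownian motion was used to find paths for a single subharmonic function by Davis and Lewis \cite{DL}, and our walk is a version of the walk on spheres \cite{Mu}. We use only classical results: the estimates of Koebe, Beurling and Littlewood--Paley (see \cite{GM}), Cartan's lemma (see \cite{Le}), and the basic inequalities for non-negative supermartingales.

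\section{Chains of discs}\label{sec:chains}

In \S\S\ref{sec:chains}--\ref{sec:step} we fix an integer $n\ge0$ and a number $\sigma\in(0,1/100]$. The letters $C,c$ denote positive constants that depend only on $n$ and $\sigma$ and may change from line to line.

Discs are closed. We write $\lambda D$ for the disc concentric with $D$ of radius $\lambda\rad D$, and $M(D,h)=\max_D|h|$. We use two standard facts.
\begin{itemize}
\item[(T)] Let $h$ be holomorphic with $|h|\le1$ on $D$, and let $D_1,D_2\subset(1-b)D$ be discs of radius at least $b\rad D$. Then $M(D_1,h)\le M(D_2,h)^\theta$, where $\theta=\theta(b)>0$. This follows from the three circles theorem.
\item[(P)] If $P$ is a polynomial of degree $m\le n$, then $M(\lambda D,P)\le\lambda^mM(D,P)$ for $\lambda\ge1$. Moreover, $D$ contains a concentric circle on which $|P|\ge cM(D,P)$.
\end{itemize}

Two discs are \emph{neighbours} if the ratio of their radii lies in $[1/2,2]$ and the distance between their centres is at most half the smaller radius. A \emph{chain} is a finite sequence of discs in which consecutive discs are neighbours. Its \emph{length} is the sum of the radii. The polygon through the centres lies in the union of the discs and is no longer than the chain. Two concentric discs can be joined by a chain of concentric discs of intermediate radii, of length at most three times the larger radius.

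We say that $|h|\ge t$ \emph{on most of} $D$ if $\{\zeta\in D:|h(\zeta)|<t\}$ can be covered by discs whose radii sum to at most $\sigma\rad D$. An inequality holds on most of a chain if it holds on most of each of its discs. We work with chains until \S\ref{sec:end}, where they are converted into a path.

\begin{lemma}\label{cartan}
Let $f$ be holomorphic with $|f|\le1$ on $4D$. Let $r=\rad D$ and $T\ge1$.
\begin{itemize}
\item[(a)] If $M(D,f)\ge e^{-T}$, then $|f|\ge e^{-CT}$ on most of $D$.
\item[(b)] If $r^nM(D,f^{(n)})\ge e^{-T}$, then $|f^{(k)}|\ge r^{-k}e^{-CT}$ on most of $D$, for each $0\le k\le n$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $|h|\le1$ on $3D$ and $M(2D,h)\ge e^{-CT}$. By Jensen's formula, $h$ has at most $CT$ zeros in $\frac52D$. Divide $h$ by their Blaschke product for that disc. Harnack's inequality for the quotient and Cartan's lemma for the product give $|h|\ge e^{-CT}$ on most of $D$, with a larger $C$. This proves (a). In (b), Cauchy's estimates give $r^kM(3D,f^{(k)})\le C$ and $r^kM(2D,f^{(k)})\ge ce^{-T}$, so the same argument applies.
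\end{proof}

\section{A random walk in a sublevel set}\label{sec:walk}

Let $f$ be transcendental entire and let $\Omega$ be a component of $\{|f|<1\}$. Then $\Omega$ is simply connected and $\Omega\ne\C$. For $z\in\Omega$ put
\[
d(z)=\dist(z,\partial\Omega),\qquad r(z)=d(z)/8,\qquad \Delta(z)=D(z,r(z)),
\]
\[
\delta(z)=-\log\frac{r(z)^nM(\Delta(z),f^{(n)})}{n!},\qquad
\eps(z)=M\bigl(\Delta(z),f-f(z)\bigr).
\]
In statements involving $\delta$ we assume $n\ge1$. Cauchy's estimate gives $r(z)^n|f^{(n)}|/n!\le4^{-n}$ on $4\Delta(z)$. Hence $\delta\ge1$, and (T) gives
\begin{equation}\label{comp}
C_1^{-1}\delta(z)\le\delta(z')\le C_1\delta(z)\qquad(z'\in\Delta(z)).
\end{equation}

Let $\rho=\rho_\Omega$ be the hyperbolic distance in $\Omega$, with curvature $-1$. Points of $2\Delta(z)$ are at hyperbolic distance less than $1$ from $z$. Koebe's theorems give
\begin{equation}\label{koebe}
|z-w|\le(e^{2\rho(z,w)}-1)\,d(w),\qquad d(z)\le e^{2\rho(z,w)}d(w).
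\end{equation}
Let $P_w$ be the Taylor polynomial of $f$ at $w$ of degree at most $n-1$. Then
\begin{equation}\label{taylor}
|P_w(z)|\le\Bigl(1+\frac{|z-w|}{d(w)}\Bigr)^{n-1}\quad(z\in\C),
\qquad M(\Delta(w),f-P_w)\le e^{-\delta(w)} .
\end{equation}

\begin{lemma}\label{propagate}
If $z,w\in\Omega$ and $\rho=\rho(z,w)$, then
$\log|f(z)-P_w(z)|\le C(1+\rho)-c\,\delta(w)e^{-\rho}$.
\end{lemma}

\begin{proof}
By \eqref{koebe} and \eqref{taylor}, $\log|f-P_w|$ is at most $-\delta(w)$ on the hyperbolic disc of radius $1/20$ about $w$. It is at most $C(1+\rho)$ on the one of radius $\rho+1$. We may assume $\rho>1/20$. Map $\Omega$ onto the unit disc with $w\mapsto0$ and apply the three circles theorem. The weight of the inner circle is at least $c\log\bigl(\tanh\frac{\rho+1}2\big/\tanh\frac\rho2\bigr)\ge ce^{-\rho}$.
\end{proof}

The \emph{walk} from $z_0\in\Omega$ is defined by
\[
z_{i+1}=z_i+\tfrac1{20}d(z_i)\,\omega_i,
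\]
where the $\omega_i$ are independent and uniformly distributed on the unit circle. The discs $\Delta(z_i)$ and $\Delta(z_{i+1})$ are neighbours, and $|f(z_{i+1})-f(z_i)|\le1/10$ by Schwarz's lemma.

If $v\ge0$ is superharmonic in $\Omega$ and $v(z_0)<\infty$, then $v(z_i)$ is a supermartingale. Hence $\PP(\sup_iv(z_i)\ge t)\le v(z_0)/t$, and $\EE v(z_\tau)\le v(z_0)$ for bounded stopping times $\tau$. This applies in particular to
\[
u=-\log|f| .
\]

\begin{lemma}\label{walk}
There is an absolute constant $c_0>0$ such that for $t,H,m\ge1$:
\begin{itemize}
\item[(a)] $\PP\bigl(d(z_i)>te^{-c_0i}d(z_0)\text{ for some }i\bigr)\le Ct^{-1/8}$;
\item[(b)] $\PP\bigl(\delta(z_i)>H\text{ for some }i\le m\bigr)\le C(\delta(z_0)+m)/H$;
\item[(c)] $\sum_i\EE\,\eps(z_i)^4\le C$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The conformal radius $Q$ of $\Omega$ satisfies $d\le Q\le4d$, $\nabla^2\log Q=-4/Q^2$ and $|\nabla Q|\le4$. Hence $\nabla^2Q^{1/8}\le-\frac14Q^{1/8-2}$. Taking circle means gives
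$\EE\bigl(Q(z_{i+1})^{1/8}\mid z_i\bigr)\le(1-c)Q(z_i)^{1/8}$.
Thus $\EE\,d(z_i)^{1/8}\le2(1-c)^id(z_0)^{1/8}$. Apply Markov's inequality and sum over $i$, with $c_0$ small.

(b) Put $X(z)=-\log(r(z)^n|f^{(n)}(z)|/n!)\ge\delta(z)$. By (T), $X\le C\delta(z_0)$ at some point of $\frac15\Delta(z_0)$. Poisson's inequality on the circle $\partial(\frac25\Delta(z_0))$ then gives $\EE X(z_1)\le C\delta(z_0)$. Since $\log|f^{(n)}|$ is subharmonic and $r(z_{i+1})\ge\frac{19}{20}r(z_i)$, the sequence $X(z_i)+n(m-i)$, $1\le i\le m$, is a non-negative supermartingale. The maximal inequality gives (b).

(c) The martingale $f(z_i)$ is bounded by $1$, so $\sum_i\EE|f(z_{i+1})-f(z_i)|^2\le1$. Given $z_i$, the $i$th term is at least $cM(\frac15\Delta(z_i),f-f(z_i))^2$. The three circles theorem, with radii $d(z_i)/40$, $d(z_i)/8$ and $d(z_i)$, shows that this maximum is at least $\eps(z_i)^2/2$.
\end{proof}

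For $n\ge1$ put $\alpha=1/(30n)$. Call $w\in\Omega$ \emph{$H$-flat} if
\[
\delta(w)\ge H\qquad\text{and}\qquad\eps(w)\ge H^{-\alpha}.
\]
Over $H$ steps, Lemma~\ref{walk}(b) gives no decay as $H\to\infty$. For flat points we can gain a power of $H$.

\begin{lemma}\label{flat}
If $H\ge C$ and $\delta(z_0)\le(\log H)^3$, then the probability that $z_i$ is $H$-flat for some $i\le H$ is at most $CH^{-\alpha}$.
\end{lemma}

\begin{proof}
Only points with $e^{-H}\le d(w)/d(z_0)\le e^H$ can be reached in $H$ steps. Among the $H$-flat points in this range, choose a maximal set $\mathcal W$ with mutual hyperbolic distances at least $1$. Put $q(\zeta)=e^{-\rho(z_0,\zeta)}$. The Green function of $\Omega$ is $g=\log\coth(\rho/2)$. The maximal inequality for $\min(g(\cdot,w),1)$ shows that the walk comes within hyperbolic distance $1$ of $w$ with probability at most $Cq(w)$. So it suffices to prove
\begin{equation}\label{goal}
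\sum_{w\in\mathcal W}q(w)\le CH^{-\alpha}.
\end{equation}
Distinct $w,w'\in\mathcal W$ satisfy $|w-w'|\ge d(w)/4$. Comparing areas, we get for each $x\in\C$ and each integer $\nu$
\begin{equation}\label{count}
\#\{w\in\mathcal W:\ 2^\nu\le d(w)<2^{\nu+1},\ |w-x|\le CH^\alpha d(w)\}\le C'H^{2\alpha}.
\end{equation}
We call $\nu$ the scale of $w$. At most $CH$ scales occur.

Fix $w\in\mathcal W$ and put $\ell=(1-\alpha)\log H$. By Lemma~\ref{propagate},
\begin{equation}\label{close}
|f(\zeta)-P_w(\zeta)|\le\exp(-cH^\alpha)\qquad\text{if }\rho(\zeta,w)\le\ell+1 .
\end{equation}
If $\rho(z_0,w)\le\ell$, then Cauchy's estimate on $2\Delta(z_0)$ gives $\delta(z_0)\ge cH^\alpha$, contrary to the hypothesis. So the geodesic from $w$ to $z_0$ contains a point $w^*$ with $\rho(w,w^*)=\ell$, and
\begin{equation}\label{qstar}
q(w)=H^{\alpha-1}q(w^*).
\end{equation}

On the arc from $w$ to $w^*$ we have $|P_w|\le2$. This arc meets every circle about $w$ of radius at most $|w-w^*|$, so (P) gives $|P_w|\le C$ on $D(w,|w-w^*|)$. On the other hand,
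\begin{equation}\label{osc}
M(\Delta(w),P_w-P_w(w))\ge H^{-\alpha}/2 .
\end{equation}
Schwarz's lemma now gives
\begin{equation}\label{near}
|w-w^*|\le CH^\alpha d(w),\qquad\text{and hence}\qquad d(w^*)\le CH^\alpha d(w).
\end{equation}
We divide $\mathcal W$ into three classes.

\smallskip
\emph{Class I: $d(w^*)\ge H^{-8\alpha}d(w)$.}
Here $\Delta(w)\subset CH^{9\alpha}\Delta(w^*)$. By \eqref{osc}, (P) and \eqref{close} we get $\eps(w^*)\ge cH^{-9n\alpha}$. Therefore
\[
q(w^*)\le CH^{18n\alpha}\int_{2\Delta(w^*)}g(z_0,\zeta)|f'(\zeta)|^2\,dA(\zeta).
\]
If $\zeta\in2\Delta(w^*)$, then $|\zeta-w|\le CH^\alpha d(w)$ and $cH^{-\alpha}\le d(w)/d(\zeta)\le CH^{8\alpha}$. By \eqref{count}, each $\zeta$ lies in $2\Delta(w^*)$ for at most $CH^{2\alpha}\log H$ points $w$ of this class. The Littlewood--Paley identity gives $\int_\Omega g(z_0,\cdot)|f'|^2dA\le\pi/2$. By \eqref{qstar}, the contribution of this class to \eqref{goal} is at most
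\[
CH^{-1+(18n+3)\alpha}\log H\le CH^{-\alpha}.
\]

\emph{Class II: $d(w^*)<H^{-8\alpha}d(w)$ and $\rho(w^*,z_0)\ge4\alpha\log H$.}
Continue along the geodesic for a further distance $4\alpha\log H$, to a point $w^{**}$. Then $q(w)=H^{-1-3\alpha}q(w^{**})$. By \eqref{koebe}, both $|w^{**}-w^*|$ and $d(w^{**})$ are at most $d(w)$.

By Beurling's estimate, $\partial\Omega\cap D(w^{**},2d(w^{**}))$ has harmonic measure at least $c$ at $w^{**}$. By Harnack's inequality it has harmonic measure at least $cq(w^{**})$ at $z_0$. Writing $\mu$ for harmonic measure at $z_0$ and using \eqref{near}, we obtain
\[
q(w)\le CH^{-1-3\alpha}\mu\bigl(D(w,CH^\alpha d(w))\bigr).
\]
By \eqref{count}, each scale contributes at most $CH^{-1-\alpha}$. So this class contributes at most $CH^{-\alpha}$.

\smallskip
\emph{Class III: $d(w^*)<H^{-8\alpha}d(w)$ and $\rho(w^*,z_0)<4\alpha\log H$.}
Now \eqref{koebe} and \eqref{near} give $|z_0-w|\le CH^\alpha d(w)$. Since $\rho(z_0,w)\le2\log H$, only $C\log H$ scales occur. By \eqref{count} and \eqref{qstar}, this class contributes at most $CH^{3\alpha-1}\log H$. This proves \eqref{goal}.
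\end{proof}

\section{States}

A \emph{state} for a transcendental entire function $f$ is a pair $(z,B)$ with $B>0$ and
\[
B/4\le|f(z)|\le B/2 .
\]
Its \emph{radius}, \emph{disc} and \emph{$n$-defect} are
\[
r=\tfrac18\dist\bigl(z,\{|f|\ge B\}\bigr),\qquad\Delta=D(z,r),\qquad
T=-\log\frac{r^nM(\Delta,f^{(n)})}{n!\,B}\ \ge0 .
\]
The state is \emph{$n$-essential} if
\[
r^nM(A\Delta,f^{(n)})\ge B/A,\qquad\text{where }A=A_n=10(40\Lambda)^n .
\]
Here $\Lambda=\Lambda_n\ge8$ is fixed in the next proof. Since $M(8\Delta,f)=B$, every state is $0$-essential and $1$-essential.

\begin{lemma}\label{essential}
Let $n\ge2$ and let $(z,B)$ be a state with disc $\Delta$. Let $\Omega_B$ be the component of $\{|f|<B\}$ containing $z$.
\begin{itemize}
\item[(a)] If the state is not $n$-essential, then $\Omega_B\subset\Lambda\Delta$ and $|f|\le CB$ on $40\Lambda\Delta$.
\item[(b)] Suppose that $\Omega_B$ contains a disc $D_0$ of radius $r_0$ such that $|f|\le B_0$ on $D_0$ and $r_0^nM(AD_0,f^{(n)})\ge bB_0$, where $b>0$. If $B/B_0$ exceeds a constant depending only on $n$ and $b$, then the state is $n$-essential.
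\end{itemize}
\end{lemma}

\begin{proof}
(a) The Taylor polynomial $P$ at $z$ of degree at most $n-1$ satisfies $|f-P|\le B/10$ on $40\Lambda\Delta$. With (P), this gives the upper bound. It also gives $M(8\Delta,P-P(z))\ge2B/5$, so $M(\Lambda\Delta,P-P(z))\ge\Lambda B/20$ by Schwarz's lemma. If $\Lambda$ is large, (P) provides a circle about $z$ in $\Lambda\Delta$ on which $|P|\ge2B$. On this circle $|f|>B$, so it encloses $\Omega_B$.

(b) Suppose that the state is not $n$-essential, and put $x=r/r_0$. By (a), $D_0\subset\Lambda\Delta$. Use Taylor's formula at the centre of $D_0$, evaluated at a point of $8\Delta$ where $|f|=B$. It gives
\[
B\le B_0(1+2\Lambda x)^{n-1}+B/10 .
\]
So if $B/B_0$ is large, then $x$ is large and $AD_0\subset A\Delta$. Comparing the two bounds for $f^{(n)}$ yields $bx^n\le B/B_0\le2(1+2\Lambda x)^{n-1}$. This bounds $x$, and hence $B/B_0$.
\end{proof}

\begin{lemma}\label{raise}
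Let $(z,B)$ be a state with radius $r$ and $n$-defect $T$, and let $K\ge2$. Define $d,\delta,\eps$ as in \S\ref{sec:walk}, for the function $f/(KB)$ and the component of $\{|f|<KB\}$ containing $z$.
\begin{itemize}
\item[(a)] We have $8r\le d(z)\le24Kr$. If $n\ge1$, then $\delta(z)\le T+\log K$.
\item[(b)] If $n\ge1$, the state is $n$-essential and $T\ge C\log K$ with $C$ large enough, then
\[
d(z)\le3Ar,\qquad\delta(z)\ge cT,\qquad\eps(z)\le2K^{-c}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
(a) Clearly $d(z)\ge8r$, and this gives the bound for $\delta$. Schwarz's lemma for $f-f(z)$ gives $B/2\le\frac32KB\cdot8r/d(z)$.

(b) Put $h=r^nf^{(n)}/(n!B)$. Then $M(\Delta,h)=e^{-T}$ and $M(A\Delta,h)\ge c$. If $d(z)>3Ar$, then $M(2A\Delta,h)\le K$, and the three circles theorem gives $c\le Ke^{-cT}$. This is excluded by the hypothesis. So $d(z)\le3Ar$, and $\Delta$ and $\Delta(z)$ have comparable radii. The other two estimates follow from (T) on $4\Delta(z)$, applied to $r(z)^nf^{(n)}/(n!KB)$ and to $f/(KB)$.
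\end{proof}

\section{The local statement}\label{sec:prop}

\begin{proposition}
Let $n\ge0$. There are constants $R\ge1$, $K_0\ge2$ and $\eta\in(0,1]$, depending only on $n,\sigma$, and for each $K\ge K_0$ a constant $E=E(n,\sigma,K)\ge1$, with the following property.

Let $f$ be transcendental entire, and let $(z,B)$ be an $n$-essential state with disc $\Delta$, radius $r$ and $n$-defect $T$. Let $\Omega$ be the component of $\{|f|<KB\}$ containing $z$, and $d=\dist(z,\partial\Omega)$. Then there is an $n$-essential state $(z',KB)$, with disc $\Delta'$, radius $r'$ and $n$-defect $T'$, and a chain from $\Delta$ to $\Delta'$, such that the following hold with $s=re^{T/\eta}$ and $s'=r'e^{T'/\eta}$.
\begin{itemize}
\item[(i)] The chain has length at most $Rd$, and $4D\subset\Omega$ for each of its discs $D$.
\item[(ii)] $|f^{(k)}|\ge E^{-1}Bs^{-k}$ on most of the chain, for each $0\le k\le n$.
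\item[(iii)] $s'\le\max(s,Er)$.
\item[(iv)] Either $r'\le r/(2K)$, or both $T\le E$ and $\rho_\Omega(z,z')\le E$.
\end{itemize}
\end{proposition}

It is important that $R$ does not depend on $K$. In the proof we normalize $KB=1$, so that \S\ref{sec:walk} applies to $\Omega$. A state $(z',1)$ with $z'\in\Omega$ has disc $\Delta(z')$ and, if $n\ge1$, defect $\delta(z')$. It is automatically $n$-essential if $K_0$ is large, by Lemma~\ref{essential}(b) with $D_0=\Delta$ and $b=1/A$.

\begin{proof}[Proof for $n=0$]
All $0$-defects are at most $\log4$. Take $\eta=1$ and run the walk from $z$. With positive probability,
\[
d(z_i)\le Ce^{-c_0i}d\quad\text{and}\quad u(z_i)\le4\log(4K)\qquad\text{for all }i .
\]
Such a walk converges to a finite point of $\partial\Omega$, where $|f|=1$. Let $\tau$ be the first index with $|f(z_\tau)|\ge1/4$. Take $z'=z_\tau$ and the chain $\Delta,\dots,\Delta(z_0),\dots,\Delta(z_\tau)$, whose first part is concentric. Then (i) is clear, (ii) follows from Lemma~\ref{cartan}(a), and (iii) follows from $d\le24Kr$. If $r'>r/(2K)$, then $\rho(z,z')\le\tau\le C\log K$. This gives (iv).
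\end{proof}

In \S\S\ref{sec:repair}--\ref{sec:step} we let $n\ge1$ and assume the Proposition for $n-1$, with the same $\sigma$.

\section{Making the top derivative large again}\label{sec:repair}

We use the notation of \S\ref{sec:walk}.

\begin{lemma}\label{repair}
There are $S_0,\eps_0>0$, depending only on $n,\sigma$, with the following property. Suppose that $z\in\Omega$, $S\ge S_0$ and
\[
\delta(z)\le S,\qquad\eps(z)\le\eps_0,\qquad S^{-1/2}\le|f(z)|\le2/5 .
\]
Then there is $z'\in\Omega$ and a chain from $\Delta(z)$ to $\Delta(z')$, of length at most $Cd(z)$, such that:
\begin{itemize}
\item[(a)] each disc $D$ of the chain satisfies $4D\subset\Omega$, and its centre $\zeta$ satisfies
\[
c|f(z)|\le|f(\zeta)|\le1/2,\qquad|f(\zeta)-f(z)|\le C\bigl(\eps(z)+1/S\bigr);
\]
\item[(b)] $|f^{(k)}|\ge d(z)^{-k}e^{-CS}$ on most of the chain, for each $1\le k\le n$;
\item[(c)] $\delta(z')\le C\log\bigl(S+\log^+(d(z)/d(z'))\bigr)$;
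\item[(d)] if $\delta(z)=S$, then $d(z')\le S^{-c}d(z)$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $d=d(z)$, $P=P_z$ and $m=\lceil S\rceil$. The constant $S_0$ is chosen last.

\smallskip
\emph{Step 1: a short walk.}
There is an outcome of the walk from $z_0=z$ such that, for $0\le i\le j\le m$,
\begin{equation}\label{short}
d(z_i)\le Ce^{-c_0i}d,\qquad d(z_j)\le S^{16}d(z_i),\qquad\delta(z_i)\le CS,\qquad|P(z_i)|\ge c|f(z)| .
\end{equation}
Indeed, by Lemma~\ref{walk} the first and third conditions each fail with probability at most $1/10$, if $C$ is large. By Lemma~\ref{walk}(a), applied from each $z_i$, the second fails with probability at most $C(m+1)S^{-2}\le1/10$.

For the fourth, note that the first condition confines the walk to a disc $D_1=D(z,Cd)$. Stop the walk when it leaves $D_1$; it then stays in $2D_1$. There the function $v=\log(M(2D_1,P)/|P|)$ is non-negative and superharmonic. Jensen's formula and (P) give $\EE v(z_1)\le C$. So with probability at least $9/10$ the stopped walk satisfies $v(z_i)\le10C$ for all $i\ge1$. Since $M(2D_1,P)\ge|f(z)|$, this proves the claim. Fix an outcome satisfying \eqref{short}.

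Let $\tau$ be the first $i\le m$ with $\delta(z_i)\le20n\log S$, and let $\tau=m$ if there is none. For $\zeta=z_j$ with $j\le\tau$, use
\[
f(\zeta)-P(\zeta)=\frac1{(n-1)!}\int_z^\zeta(\zeta-w)^{n-1}f^{(n)}(w)\,dw
\]
along the polygon $z_0,\dots,z_j$. On $[z_i,z_{i+1}]$ we have $|\zeta-w|\le CS^{17}r(z_i)$ and $|f^{(n)}|\le CS^{-20n}r(z_i)^{-n}$. Hence
\begin{equation}\label{fP}
|f(\zeta)-P(\zeta)|\le1/S .
\end{equation}
Cauchy's estimates give $|P-f(z)|\le C\eps(z)$ on $4D_1$. Thus, if $\eps_0$ is small, the chain $\Delta(z_0),\dots,\Delta(z_\tau)$ satisfies (a), even with $|f|\le0.45$ at the centres. It has length at most $Cd$, and it satisfies (b) by Lemma~\ref{cartan}(b).

If $\delta(z_\tau)\le20n\log S$, take $z'=z_\tau$. Then (c) holds. If $\delta(z)=S$, then \eqref{comp} forces $\tau\ge c\log S$, and (d) follows from \eqref{short}.

Otherwise put $y=z_m$. The proof of \eqref{fP} now applies to every $\zeta\in\Delta(y)$. Therefore
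\begin{equation}\label{y}
d(y)\le Ce^{-c_0S}d,\qquad\delta(y)\le CS,\qquad\eps(y)\le3/S .
\end{equation}
We continue the chain from $\Delta(y)$.

\smallskip
\emph{Step 2: a state for $F=f'$.}
Since $|f(y)|\le1/2$ and $|f|=1$ on $\partial\Omega$, there is a point $\xi$ with
\begin{equation}\label{xi}
|\xi-y|\le d(y),\qquad|F(\xi)|\ge\frac1{2d(y)} .
\end{equation}
By Lemma~\ref{cartan}(b) and $\sigma\le1/100$, there is a circle $\Gamma$ about $y$, of radius between $r(y)/4$ and $r(y)/2$, on which $|F|\ge e^{-CS}d(y)^{-1}$ and $|f^{(n)}|\ge e^{-CS}d(y)^{-n}$. Let $w_0$ maximize $|F|$ on $\Gamma$, and put $B_0=2|F(w_0)|$. Then $(w_0,B_0)$ is a state for $F$, and by \eqref{y}
\begin{equation}\label{B0}
e^{-C_2S}\le B_0d(y)\le C/S .
\end{equation}

Let $r_0$ and $\Delta_0$ be its radius and disc. By \eqref{xi} and \eqref{B0}, $r_0\le|w_0-\xi|/8\le\frac{17}{16}r(y)$. Since $|F'|\le Cd(y)^{-2}$ on $4\Delta(y)$, we also have $r_0\ge e^{-CS}d(y)$. The lower bound for $|f^{(n)}(w_0)|$ now shows that the $(n-1)$-defect of this state is at most $CS$.

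The state is $(n-1)$-essential. Suppose not, and apply Lemma~\ref{essential}(a) to $F$, with $\Lambda=\Lambda_{n-1}$. Since $|F|\le B_0/2$ on $\Gamma$, we get $\Gamma\subset\Lambda\Delta_0$. Hence $r(y)\le4\Lambda r_0$ and $\xi\in40\Lambda\Delta_0$. Thus $|F(\xi)|\le CB_0$, which contradicts \eqref{xi} and \eqref{B0} for large $S$.

Extend the chain from $\Delta(y)$ to its neighbour $D(w_0,r(y))$, and then concentrically to $\Delta_0$. These discs satisfy (a) by \eqref{y}, since $|f(z)|\ge S^{-1/2}$. They satisfy (b) by Lemma~\ref{cartan}(b).

\smallskip
\emph{Step 3: using the induction hypothesis.}
Let $R,K_0,\eta$ be the constants of the Proposition for $n-1$. Fix $K\ge K_0$ such that
\begin{equation}\label{K}
C_2\log(1+R)\le\tfrac12c_0\log K .
\end{equation}
Then $K$ and $E$ depend only on $n,\sigma$. Apply that Proposition repeatedly to $F$. We obtain states $(w_i,B_i)$ with $B_i=K^iB_0$, with associated $\Delta_i,r_i,T_i,s_i$, and chains $\mathcal C_i$ from $\Delta_i$ to $\Delta_{i+1}$. By (i) and Lemma~\ref{raise}(a), $\mathcal C_i$ has length at most $Cr_i$. In particular $r_{i+1}\le Cr_i$.

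Put $a_i=B_ir_i$, and let $N$ be the first index with
\[
T_N\le E\qquad\text{and}\qquad a_N\ge(S+N)^{-2}.
\]
For $i<N$, either $T_i>E$ and (iv) gives $a_{i+1}\le a_i/2$, or $a_{i+1}\le Ca_i\le C(S+i)^{-2}$. Since $a_0\le C/S$, it follows that
\begin{equation}\label{suma}
\sum_{i\le N}a_i\le C/S .
\end{equation}
If $N$ were infinite, then $\sum r_i<\infty$, so the $w_i$ would stay bounded while $|F(w_i)|\to\infty$. Hence $N$ is finite. Put $z'=w_N$ and append $\mathcal C_0,\dots,\mathcal C_{N-1}$ to the chain.

We have $|F|<B_{i+1}$ on $4D$ for $D\in\mathcal C_i$, and $|F|\le B_N$ on $8\Delta_N$. Integrating $F$ and using \eqref{suma}, we get $|f-f(y)|\le C/S$ on all these discs. This proves (a) for the new discs. It also shows that $8\Delta_N\subset\Omega$, so $\Delta_N\subset\Delta(z')$.

Next we bound the length. Let $\ell_i$ be $2d(y)$ plus the total length of $\mathcal C_0,\dots,\mathcal C_{i-1}$, so that $|w_i-\xi|\le\ell_i$. If $B_{i+1}\le1/(2d(y))$, then (i) and \eqref{xi} give $\ell_{i+1}\le(1+R)\ell_i$. By \eqref{B0}, this case covers an initial segment of at most $C_2S/\log K$ indices. For each later index, $\mathcal C_i$ has length at most $Ca_i/B_i\le Ca_id(y)$. By \eqref{K}, \eqref{suma} and \eqref{y},
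\begin{equation}\label{ellN}
d(z')\le\ell_N\le Ce^{c_0S/2}d(y)\le Ce^{-c_0S/2}d .
\end{equation}
This proves (d).

By (iii) and \eqref{ellN}, $s_i\le\max(s_0,E\ell_N)\le e^{CS}d(y)$ for $i<N$. So (ii) and \eqref{B0} give
\[
|f^{(k)}|=|F^{(k-1)}|\ge e^{-CS}d(y)^{-k}\ge e^{-CS}d^{-k}
\]
on most of $\mathcal C_i$, for $1\le k\le n$. This is (b).

\smallskip
\emph{Step 4: the last discs.}
Finish the chain concentrically from $\Delta_N$ to $\Delta(z')$. This preserves (a) and the length bound. By the choice of $N$, each of these discs $D$ satisfies
\[
(\rad D)^nM(D,f^{(n)})\ge ca_N\ge c(S+N)^{-2}.
\]
Put $\lambda=\log(d/d(z'))\ge0$. From $K^NB_0/4\le|f'(z')|\le1/d(z')$ and \eqref{B0} we get $N\le C(S+\lambda)$. This proves (c). Finally, Lemma~\ref{cartan}(b) gives
\[
|f^{(k)}|\ge d^{-k}e^\lambda(S+\lambda)^{-C}\ge d^{-k}e^{-CS}
\]
on most of each of these discs, for $1\le k\le n$.
\end{proof}

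\section{The induction step}\label{sec:step}

We now prove the Proposition for $n$. Recall that $KB=1$, so $1/(4K)\le|f(z)|\le1/(2K)$.

The parameters are chosen in the following order. First $\eta$ is chosen small. The two requirements on it, in Steps 1 and 3, involve only constants from the preceding sections. Thus $\eta$ depends only on $n,\sigma$, and other constants $C,c$ may depend on it. Then $K_0$ is chosen large. Given $K\ge K_0$, we put $U=8\log(C_3K)$ with $C_3$ large. We then choose $L_*$ large in terms of $K$, next $T_0$ large in terms of $K$ and $L_*$, and finally $E$. \emph{Constants denoted by $C,c$ do not depend on $K$.}

\subsection*{Step 1: the starting point}

Join $\Delta$ concentrically to $\Delta(z)$. By Lemma~\ref{cartan}(b),
\begin{equation}\label{first}
|f^{(k)}|\ge d^{-k}e^{-C(T+\log K)}
\end{equation}
on most of this chain. We shall choose a number $s_*\le\max(s,Er)$ and put
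\[
L(\zeta)=\log\frac{s_*}{d(\zeta)} .
\]
We shall also extend the chain to a disc $\Delta(y_1)$ such that, with $L_1=L(y_1)$,
\begin{equation}\label{start}
L_1\ge L_*,\qquad\delta(y_1)\le(\log L_1)^2,\qquad|f(y_1)|\le1/2 .
\end{equation}
The chain up to this point will have length at most $Cd$. It will satisfy $|f|\ge c/K$ at the centres, and $|f^{(k)}|\ge s_*^{-k}$ on most of it for $1\le k\le n$.

\emph{Case A: $T\le T_0$.} Take $y_1=z$ and $s_*=e^{L_1}d$, where $L_1$ is a sufficiently large constant depending on $K,L_*,T_0$. All requirements follow from Lemma~\ref{raise}(a) and \eqref{first}.

\emph{Case B: $T>T_0$.} Take $s_*=s$. By Lemma~\ref{raise}, we have $d\le3Ar$, $cT\le\delta(z)\le2T$ and $\eps(z)\le\eps_0$. Apply Lemma~\ref{repair} with $S=\delta(z)$, and call the resulting point $y_1$. Then
\begin{equation}\label{caseB}
d(y_1)\le CT^{-c}r .
\end{equation}
On most of the chain, $|f^{(k)}|\ge r^{-k}e^{-CT}\ge s^{-k}$ for $1\le k\le n$, provided $\eta$ is small. With $\lambda=\log(d/d(y_1))\ge0$, we have $L_1\ge T+\lambda-\log(3A)$ and $\delta(y_1)\le C\log(2T+\lambda)$. So \eqref{start} holds if $T_0$ is large.

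\subsection*{Step 2: one round}

We construct points $y_1,y_2,\dots$, one in each round, until a round succeeds in the sense defined below. Put
\[
\beta=\alpha/2,\qquad L_j=L(y_j),\qquad V_j=u(y_j)+L_j^{-\beta}.
\]
We maintain the conditions
\begin{equation}\label{inv1}
|f(y_j)|\le1/2,\qquad\delta(y_j)\le(\log L_j)^2,
\end{equation}
\begin{equation}\label{inv2}
L_{j+1}\ge L_j+L_j^{1/3},\qquad V_{j+1}\le\Bigl(1+\frac1{10j^2}\Bigr)V_j .
\end{equation}
They imply $L_j\ge\max(j,L_*)$ and, by the choice of $C_3$, that $V_j\le2V_1\le U/4$.

Suppose that $y_j$ has been constructed. Run the walk from $z_0=y_j$ and put $H=\eta L_j/2$. By Lemma~\ref{walk}(b) and (c), for a small constant $c_1<1/2$ there is an integer $m\in[c_1H,2c_1H]$ such that
\begin{equation}\label{m}
\PP\bigl(\delta(z_i)>H\text{ for some }i\le m\bigr)\le\tfrac14,\qquad\EE\,\eps(z_m)^4\le C/H .
\end{equation}
Let $\tau$ be the first $i\ge0$ for which at least one of the following holds:
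\[
\delta(z_i)>H,\qquad u(z_i)>U,\qquad|f(z_i)|\ge1/4,\qquad i=m .
\]
Call an outcome \emph{good} if it has all of the following properties:
\begin{itemize}
\item[(G1)] $d(z_i)\le C_4j^{16}e^{-c_0i}d(y_j)$ for all $i$;
\item[(G2)] $\delta(z_i)\le H$ for $i\le\sqrt H$;
\item[(G3)] no $z_i$ with $i\le m$ is $H$-flat;
\item[(G4)] $\eps(z_m)<H^{-\alpha}$.
\end{itemize}
Take $C_4$ large. By Lemmas~\ref{walk} and~\ref{flat} and by \eqref{m}, the probability $p$ that the outcome is not good satisfies
\begin{equation}\label{p}
p\le\frac1{20j^2}+CH^{-\alpha}\le\frac1{10}.
\end{equation}
For a good outcome, (G1) gives
\begin{equation}\label{L}
L(z_i)\ge L_j+c_0i-17\log L_j\ge L_j/2 .
\end{equation}

The round \emph{succeeds} if some good outcome has $|f(z_\tau)|\ge1/4$ and $\delta(z_\tau)\le H$. In that case fix such an outcome, append $\Delta(z_0),\dots,\Delta(z_\tau)$ to the chain, put $z'=z_\tau$, and stop. Note that $|f(z')|\le1/2$, so $(z',1)$ is a state.

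Suppose that the round does not succeed. Then a good outcome with $\tau<m$ has $\delta(z_\tau)>H$ or $u(z_\tau)>U$. Each of these events has probability at most $1/4$, by \eqref{m} and by $u(y_j)\le U/4$. Hence $\PP(\tau=m)\ge1/4$. Define $c_2\in(0,1)$ by $1-c_2=(1+c_0c_1\eta/4)^{-\beta}$, and put
\[
W=u(z_\tau)+L_j^{-\beta}\bigl(1-c_2\mathbf 1_{\{\tau=m\}}\bigr)\ge0 .
\]
Then $\EE W\le V_j-\frac14c_2L_j^{-\beta}$. So there is a good outcome with
\begin{equation}\label{W}
W\le\frac{\EE W}{1-p}\le(1+2p)V_j-\tfrac14c_2L_j^{-\beta}.
\end{equation}
Fix it. Since $W<U$, we have $u(z_\tau)<U$. Therefore $\delta(z_\tau)>H$ or $\tau=m$. In either case (G2)--(G4) give
\[
\tau\ge\sqrt H,\qquad\eps(z_\tau)<H^{-\alpha}.
\]
The walk did not stop at time $\tau-1$, so $\delta(z_\tau)\le C_1H$ by \eqref{comp}, and $e^{-U}\le|f(z_\tau)|\le\frac14+\frac1{10}$. For large $L_*$ we may thus apply Lemma~\ref{repair} at $z_\tau$ with $S=C_1H$. Call the resulting point $y_{j+1}$. Append $\Delta(z_0),\dots,\Delta(z_\tau)$ and the chain of that lemma.

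We check \eqref{inv1} and \eqref{inv2}. Since $d(y_{j+1})\le Cd(z_\tau)$, \eqref{L} gives
\[
L_{j+1}\ge L_j+c_0\tau/2\ge L_j+L_j^{1/3}.
\]
If $\tau=m$, the first of these inequalities also gives $L_{j+1}^{-\beta}\le(1-c_2)L_j^{-\beta}$. By Lemma~\ref{repair}(c), $\delta(y_{j+1})\le C\log(CL_{j+1})\le(\log L_{j+1})^2$. By Lemma~\ref{repair}(a), $|f(y_{j+1})|\le1/2$ and $u(y_{j+1})\le u(z_\tau)+Ce^UH^{-\alpha}$. Using \eqref{p} and \eqref{W}, we obtain
\[
V_{j+1}\le W+Ce^UH^{-\alpha}\le\Bigl(1+\frac1{10j^2}\Bigr)V_j+Ce^UL_j^{-\alpha}-\tfrac14c_2L_j^{-\alpha/2}.
\]
For large $L_*$ the last two terms have a negative sum. This completes the round.

\subsection*{Step 3: conclusion}

By (G1) and Lemma~\ref{repair}, round $j$ adds length at most $Cj^{16}d(y_j)$. By \eqref{inv2}, $d(y_{j+1})\le d(y_j)/e$. So all the rounds together add length at most $Cd(y_1)\le Cd$. If no round succeeded, the $y_j$ would converge to a finite point of $\partial\Omega$. This is impossible because $|f(y_j)|\le1/2$. So some round succeeds, say round $J$. All discs used satisfy $4D\subset\Omega$, so (i) holds with $R$ independent of $K$.

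\emph{Proof of (ii).} At every centre of the chain, $|f|\ge ce^{-U}$. So Lemma~\ref{cartan}(a) gives (ii) for $k=0$. Let $1\le k\le n$. In round $j$ we have $\delta(z_i)\le C_1H$ for $i\le\tau$. Lemma~\ref{cartan}(b), Lemma~\ref{repair}(b) and \eqref{L} show that, on most of the discs added in that round,
\[
|f^{(k)}|\ge s_*^{-k}e^{L_j/2-C_5H}=s_*^{-k}e^{(1-C_5\eta)L_j/2}.
\]
Here $C_5$ does not depend on $\eta$, and we require $\eta\le1/C_5$. Then $|f^{(k)}|\ge s_*^{-k}$ on most of the whole chain. Since $s_*/s$ is bounded in terms of $n,\sigma,K$, this gives (ii).

\emph{Proof of (iii).} By \eqref{L}, $T'=\delta(z')\le\eta L_J/2\le\eta L(z')$. Hence $s'\le s_*\le\max(s,Er)$.

\emph{Proof of (iv).} In Case B, \eqref{caseB} gives $r'\le Cd(y_1)\le r/(2K)$ if $T_0$ is large. In Case A with $J\ge2$, we have
\[
r'\le Cd(y_2)\le CKr\exp(-L_*^{1/3})\le r/(2K).
\]
In Case A with $J=1$, (G1) gives $r'\le CKre^{-c_0\tau}$. So either $r'\le r/(2K)$, or $\rho(z,z')\le\tau\le C\log K$. Since $T\le T_0$ in Case A, (iv) follows. The Proposition is proved. \qed

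\section{Proof of Theorem~\ref{main}}\label{sec:end}

For $n\ge1$ put $\sigma_n=1/(100(n+1))$ and $\kappa_n=1/(3n^2)$. Let $R_n,\eta_n$ be the constants of the Proposition for $n,\sigma_n$. Fix an admissible $K_n$ with
\begin{equation}\label{Kn}
K_n\ge(2+R_n)^{2/\kappa_{n+1}},\qquad K_n\ge8(1+3A_{n+1}R_n)^n,
\end{equation}
and let $E_n$ be the corresponding constant $E$.

The function $f$ is unbounded in $G$. Otherwise $\log(|f|/a)$, extended by zero outside $G$, would be a bounded non-constant subharmonic function in $\C$. Choose $x_0\in G$ such that $B_0=2|f(x_0)|>\max(4,E_1)\,a$. The state $(x_0,B_0)$ is $1$-essential. Schwarz's lemma gives $|f|>B_0/4$ on its disc $\Delta_0$, so $\Delta_0\subset G$.

We construct states $(x_i,B_i)$, with discs $\Delta_i$ and radii $r_i$, and chains $\mathcal C_i$ from $\Delta_i$ to $\Delta_{i+1}$. The construction has phases $n=1,2,\dots$. In phase $n$ we apply the Proposition repeatedly with $n,\sigma_n,K_n$. We must show that we can pass from each phase to the next with good estimates.

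Let $\ell_i$ be $|x_0|+r_0$ plus the total length of $\mathcal C_0,\dots,\mathcal C_{i-1}$. Put $\varphi(B)=\min\{|z|:|f(z)|\ge B\}$. Since $f$ is transcendental, $\varphi(B)=B^{o(1)}$ as $B\to\infty$. Since $|x_i|\le\ell_i$, property (i) gives, in phase $n$,
\begin{equation}\label{rec}
\ell_{i+1}\le(1+R_n)\ell_i+R_n\varphi(K_nB_i).
\end{equation}

\medskip\noindent\textbf{Claim.}
\emph{If phase $n$ is continued indefinitely, then $\ell_i\le B_i^{\kappa_{n+1}}$ for all large $i$. Moreover, infinitely many of the states are $(n+1)$-essential and have $(n+1)$-defect bounded by a constant depending only on $n$.}

\begin{proof}
By \eqref{Kn} and \eqref{rec}, $\ell_i=O(B_i^{\kappa_{n+1}/2})$. This gives the first assertion.

The components of $\{|f|<B_i\}$ containing $x_i$ increase with $i$, so they all contain $\Delta_0$. Since $f^{(n+1)}\not\equiv0$, Lemma~\ref{essential}(b) shows that all states with large $i$ are $(n+1)$-essential.

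The second alternative in (iv) occurs infinitely often. Otherwise $\sum r_i<\infty$, and the $x_i$ would stay bounded while $|f(x_i)|\to\infty$. Take a large $i$ for which it occurs, and let $T$ be the $(n+1)$-defect of $(x_i,B_i)$. We apply Lemmas~\ref{propagate} and~\ref{raise} with $n+1$ in place of $n$, in the component of $\{|f|<B_{i+1}\}$ containing $x_i$. Constants now depend only on $n$.

We may assume $T\ge C\log K_n$. Then $d(x_i)\le3A_{n+1}r_i$ and $\delta(x_i)\ge cT$. By (i), $|x_{i+1}-x_i|\le3A_{n+1}R_nr_i$. Let $P$ be the Taylor polynomial of $f$ at $x_i$ of degree at most $n$. Cauchy's estimates on $\Delta_i$ and \eqref{Kn} give $|P(x_{i+1})|\le B_{i+1}/8$. But $|f(x_{i+1})|\ge B_{i+1}/4$ and $\rho(x_i,x_{i+1})\le E_n$. So Lemma~\ref{propagate} gives
\[
-\log8\le C(1+E_n)-cTe^{-E_n},
\]
which bounds $T$.
\end{proof}

We end phase $n$, and begin phase $n+1$, at one of the states provided by the Claim. Its level $B_i$ can be taken as large as we wish.

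Consider phase $n\ge2$. At its start we have $\ell_i\le B_i^{\kappa_n}$. If the starting level is large enough, \eqref{Kn} and \eqref{rec} show that this inequality persists throughout the phase. At the start, the quantity $s_i$ of the Proposition is at most $b_nr_i$, where $b_n\ge E_n$ depends only on $n$. By (iii), $s_i\le b_n\ell_i\le b_nB_i^{\kappa_n}$ throughout the phase. If the starting level is large enough, (i) and (ii) therefore give the following for every chain $\mathcal C_i$ of phase $n$:
\begin{equation}\label{final}
\begin{gathered}
|f^{(k)}|\ge B_i^{1-1/n}>a\quad\text{on most of }\mathcal C_i\qquad(0\le k\le n),\\
|f|\le B_i^{1+1/n}\quad\text{on the discs of }\mathcal C_i,\qquad\quad 4\ell_{i+1}\le B_i^{1/n}.
\end{gathered}
\end{equation}
In phase $1$ we use only that $|f|\ge B_0/E_1>a$ on most of each chain.

It remains to draw the path. Concatenate all the chains. In a disc of radius $r$ from phase $n$, the exceptional discs for $f,\dots,f^{(n)}$ have total radius at most $(n+1)\sigma_nr=r/100$. So the disc has a horizontal chord and a vertical chord, each within $r/20$ of the centre, that avoid all of them. These two chords meet. By the definition of neighbours, the horizontal chord also meets the vertical chord of the next disc.

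Following vertical and horizontal chords alternately, we obtain a polygonal path $\gamma$. A disc of radius $r$ contributes length at most $4r$. The path starts in $\Delta_0\subset G$ and satisfies $|f|>a$, so it stays in $G$.

Parametrize $\gamma$ by arc length. If $\gamma(t)$ lies on the part contributed by a chain $\mathcal C_i$ of phase $n\ge\max(k,2)$, then \eqref{final} gives
\[
t\le B_i^{1/n},\qquad|f^{(k)}(\gamma(t))|\ge B_i^{1-1/n},\qquad|f(\gamma(t))|\le B_i^{1+1/n}.
\]
In particular $f\to\infty$ along $\gamma$, so $\gamma$ tends to infinity. For such $t>1$,
\[
\frac{\log|f^{(k)}(\gamma(t))|}{\log t}\ge n-1,\qquad
\frac{\log|f^{(k)}(\gamma(t))|}{\log|f(\gamma(t))|}\ge\frac{n-1}{n+1}.
\]
Each phase is finite, so $n\to\infty$ as $t\to\infty$. This proves the theorem. \qed

\end{document}
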